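\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\koniec}{\begin{flushright}$\Box$\end{flushright}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\title{Folded hyper--K\"ahler structures on closed four--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a closed oriented four--manifold carries a folded (ambipolar) hyper--K\"ahler structure after connected sum with sufficiently many copies of $S^2\times S^2$ if and only if its signature is divisible by four. In particular every finitely presented group is the fundamental group of a closed folded hyper--K\"ahler manifold. We start from three two--forms which are not closed, concentrate their exterior derivatives on many circles, and replace each circle by a Gibbons--Hawking dipole. The result is corrected to an exact solution by a subelliptic analysis across the folds.
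\end{abstract}
\maketitle

\section{Introduction}
In Penrose's twistor correspondence \cite{penrose} the points of a hyper--K\"ahler four--manifold are real rational curves in a complex three--fold, with normal bundle $\OO(1)\oplus\OO(1)$. The family of curves may continue past a hypersurface $S$ on which this bundle becomes $\OO(2)\oplus\OO$. At a fold in the sense of Hitchin \cite{H} the three K\"ahler forms stay smooth across $S$, while the metric blows up and changes from positive to negative definite. Dunajski, Gundry and Tod \cite{DGT} analysed these jumps for Gibbons--Hawking metrics, where $S$ is the zero set of the harmonic function, and Bielawski and Peternell \cite{BP} studied the hypercomplex case. Niehoff and Reall \cite{NR} showed that the same geometry, which they call ambipolar, is forced on the base of a supersymmetric five--dimensional space--time at an evanescent ergosurface.

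Real--analytic data on $S$ generate a solution near $S$ \cite{H,B,NR}, but little is known globally. A closed hyper--K\"ahler four--manifold without folds is a torus or a K3 surface. The closed folded examples that we know of are Hitchin's two--sphere bundles over surfaces, their deformations constructed by Biquard \cite{B}, and those given by the Gibbons--Hawking ansatz. This leaves open how much of the classical rigidity survives folding. Every closed oriented four--manifold is folded symplectic \cite{CdS}, and even folded K\"ahler \cite{Bay}, but those structures are not subject to the Einstein equations.

We shall settle the question up to stabilisation. Theorem \ref{main} states that for a closed oriented four--manifold $M$ the connected sum
\[
M\,\#\,n(S^2\times S^2)
\]
is folded hyper--K\"ahler for all large $n$ if the signature $\sigma(M)$ is divisible by four, and for no $n$ otherwise. The nearest precedent is the theorem of Taubes \cite{T} that every closed oriented four--manifold becomes conformally anti--self--dual after enough connected sums with $\overline{\mathbb{CP}}{}^2$. The idea of absorbing an error by a dense array of small exact solutions is his.

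In Section \ref{sec_frames} we describe folds by degenerate frames and derive the obstruction. In Section \ref{sec_formal} we construct triples of two--forms which satisfy the algebraic conditions everywhere, but are closed only near the fold. Section \ref{sec_lin} reduces the linearised equation to a subelliptic scalar operator.

The main construction is in Section \ref{sec_surgery}. There the triple is made closed by surgeries modelled on a Gibbons--Hawking metric with two centres of opposite sign. In Section \ref{sec_solve} we perturb it to an exact solution. The outcome, Theorem \ref{gluing}, is also an approximation theorem: the solution is close to the initial triple outside a set of small volume.

\section{Folds as degenerate frames}
\label{sec_frames}
Manifolds and forms are real and smooth, and $(i,j,k)$ is a cyclic permutation of $(1,2,3)$ unless these indices are summed. As in \cite{Don}, we work with triples $\omega=(\omega_1,\omega_2,\omega_3)$ of two--forms on a four--manifold $M$. Let $Q(\omega,\omega')$ be the symmetric trace--free part of the matrix $\omega_i\wedge\omega'_j$, and set
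\[
Q(\omega)=Q(\omega,\omega),\qquad v=v(\omega)=\frac13\sum_i\omega_i\wedge\omega_i .
\]
A \emph{formal structure} is a triple with $Q(\omega)=0$ such that
\begin{itemize}
\item $v$ vanishes transversally along a hypersurface $S$, the fold, which may be empty;
\item along $S$ we have locally $\omega_i=\theta\wedge e_i$, where $(\theta,e_1,e_2,e_3)$ is a coframe of $M$ and $\theta$ pulls back to a contact form on $S$.
\end{itemize}
A \emph{folded hyper--K\"ahler structure} is a formal structure with $d\omega=0$. These are the $\alpha$--folds of \cite[\S5]{H}, and the condition along $S$ is that of \cite[Definition 3.1]{NR}. As in \cite{DGT,NR}, we do not impose the reflection symmetry assumed in \cite{B}. We allow $S$ and its two sides to be disconnected, as happens for multi--centre Gibbons--Hawking metrics.

\begin{theo}
\label{main}
Let $M$ be a closed connected oriented four--manifold. The following are equivalent.
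\begin{enumerate}
\item $M\#n(S^2\times S^2)$ admits a folded hyper--K\"ahler structure for some $n\geq0$.
\item $M\#n(S^2\times S^2)$ admits a folded hyper--K\"ahler structure for all large $n$.
\item $\sigma(M)\equiv0 \pmod 4$.
\end{enumerate}
If the contact structure on the fold is required to be co--orientable, the same holds with {\rm(3)} replaced by the condition that $M$ is spin.
\end{theo}

\subsection{Frames}
We use the description of hyper--K\"ahler metrics by vector fields \cite{AJS,MN}. Let $J_1,J_2,J_3$ be left multiplication by the imaginary units on $\HH$. Let $\rho:\HH\to T_pM$ be linear, with $X_0,\dots,X_3$ the images of the standard basis, and let $\nu$ be a volume form. The triple
\be
\label{frame}
\omega_i=\nu(X_0,X_i,\cdot,\cdot)+\nu(X_j,X_k,\cdot,\cdot)
\ee
has $Q=0$ and $v=2\nu(X_0,\dots,X_3)\nu$. If $\rho$ is invertible, it consists of the K\"ahler forms of the $J_i$ for the metric $g(X_a,X_b)=\nu(X_0,\dots,X_3)\delta_{ab}$. Every \emph{non--degenerate} triple, that is, one with $Q=0$ and $v\neq0$, arises in this way. The maps of rank three give exactly the triples $\theta\wedge e_i$, with $\ker\theta=\mathrm{im}\,\rho$.

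The map $Q$ is a submersion on linearly independent triples, so its zeros there form a manifold of dimension $13$. Let $\TT_\nu$ be the set of triples (\ref{frame}) with $\mathrm{rank}\,\rho\geq3$.

\begin{lemma}
\label{lem_frame}
The set $\TT_\nu$ is open in this manifold and disjoint from $\TT_{-\nu}=-\TT_\nu$. The map $\rho\mapsto\omega$ is a principal $SU(2)$--bundle over $\TT_\nu$.
\end{lemma}
{\bf Proof.} The triple is equivalent to the three bivectors $X_0\wedge X_i+X_j\wedge X_k$. The group $SU(2)$ acts freely on the maps $\rho$ by right multiplication on $\HH$, and is the stabiliser of the standard bivectors in $GL(4,\R)$. So at rank four the map is a submersion whose fibres are the orbits.

At rank three use $SU(2)$ to arrange $X_0=0$. The bivectors $X_j\wedge X_k$ then determine the $X_i$ up to a common sign. Varying the $X_i$ within their span gives nine independent variations of the bivectors. Varying $X_a$ by $b_aW$, with $W$ transverse to the span, gives $W\wedge(b_0X_i+b_jX_k-b_kX_j)$, and so four more. Thus the map is again a submersion.

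A non--degenerate triple determines $g$ and $v$, and hence the sign of $\nu$. Such triples are dense in the open sets $\TT_{\pm\nu}$, which are therefore disjoint.
\koniec

A formal structure thus determines an orientation of $M$, which is reversed by $\omega\mapsto-\omega$. Given a positive $\nu$, it determines a Euclidean bundle $E$ of rank four with endomorphisms $J_1,J_2,J_3$, and a bundle map $\rho:E\to TM$ for which (\ref{frame}) holds.

\subsection{The signature}
Let $M_\pm$ be the closures of the sets where $\pm v>0$.

\begin{prop}
\label{prop_sign}
If a closed connected oriented four--manifold has a formal structure, then
\be
\label{signature}
3\sigma(M)+2\big(\chi(M_+)-\chi(M_-)\big)=0,
\ee
and $\sigma(M)\equiv0\pmod4$. If the contact structure is co--orientable then $M$ is spin.
\end{prop}
{\bf Proof.} We may assume that $\nu$ is positive. Put $x=v/\nu$. Near $S$ choose a line bundle $C\subset TM$ transverse to $\ker\theta$, and let $K=\rho^{-1}(C)$. For a complement $E'$ of $K$ we have $TM=C\oplus\rho(E')$, and $\rho|_K$ is $x$ times an isomorphism $K\to C$. Replace this factor $x$ by $x+\sqrt{-1}\,\kappa(x)$, where $\kappa$ is a bump function at $0$. This turns $\rho$ into an isomorphism $E\otimes\C\cong TM\otimes\C$. Since $E$ is an $SU(2)$--bundle,
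\[
3\sigma(M)=p_1(E)=-2e(E).
\]
The image of $\rho$ is transverse to $S$, so $E$ has a section with isolated zeros whose image is transverse to $S$. The Poincar\'e--Hopf theorem on $M_\pm$ gives $e(E)=\chi(M_+)-\chi(M_-)$, which proves (\ref{signature}). Hence $\sigma(M)$ is even. So is $\chi(M)=\chi(M_+)+\chi(M_-)$, which has the same parity, and (\ref{signature}) now gives divisibility by four.

In the co--orientable case $C$ and $K$ are trivial. Multiplication by $x+\sqrt{-1}\,\kappa(x)$ on $K\oplus\R\cong\C$ then gives $E\oplus\R\cong TM\oplus\R$, and $E$ is spin.
\koniec

\section{Formal structures}
\label{sec_formal}
\subsection{Folds from contact structures}
A non--degenerate triple on a collar $(0,1)\times S$, with coordinate $x$, induces a framing of $S$ given by the projections of the vectors $J_i\p_x$. This framing determines the triple up to homotopy and an overall sign. On either side of a fold we use the normal direction which points away from the fold.

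\begin{prop}
\label{prop_fold}
Let $\xi$ be a real--analytic contact structure, not necessarily co--orientable, on a closed connected three--manifold $S$. Let $Y$ be a framing with the contact orientation. Then a neighbourhood of $\{0\}\times S$ in $\R\times S$ carries a folded hyper--K\"ahler structure with fold $(S,\xi)$, consisting of exact forms. The framings induced on the two sides are homotopic to $Y$ and $RY$, where $R$ is the half--turn about the normal to $\xi$.
\end{prop}
{\bf Proof.} Fix a positive analytic volume form $\upsilon$, and call a vector field $X$ exact if $\iota_X\upsilon$ is exact. The projections of the $Y_i$ to $\xi$ span $\xi$. We first deform them, through triples which span $\xi$, to exact fields.

In a Darboux ball $\xi$ is spanned by $Z=\p_1+y_2\p_3$ and $W=\p_2$. After rescaling vector fields by the density of $\upsilon$ we may compute as if $\upsilon=d^3y$. For a compactly supported function $F$ the field
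\[
\mathcal{R}F=(Z^2F)\,W+\big((ZW-2WZ)F\big)\,Z
\]
has divergence $[[W,Z],Z]F=0$, and so is exact. (This is a component of Rumin's operator \cite{Rum}.) Another choice of Darboux coordinates exchanges the roles of $Z$ and $W$. Hence our triple is a finite sum of terms $c\otimes W$, where $c$ is an $\R^3$--valued function with compact support in a Darboux ball. We replace these terms by exact ones, one at a time.

In the ball of a given term write the current triple as $b\otimes W+b'\otimes Z$. It spans $\xi$ precisely when $b'\neq0$ and $b\in\R^3\setminus\R b'$. This set is connected and its convex hull is $\R^3$. The loop lemma of convex integration \cite[\S2.4.1]{Gro} therefore gives a smooth family of loops $t\mapsto B(y,t)$ in $\R^3\setminus\R b'(y)$ with average $b-c$. The family contracts within these sets to the constant loops $b(y)$, and both it and the contraction are constant outside a compact set. Solve $\p_t^2G=B-(b-c)$ with $G$ periodic and of average zero, and put $F=\lambda^{-2}G(y,\lambda y_1)$. Replacing $c\otimes W$ by $\mathcal RF$ gives the triple
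\[
B(y,\lambda y_1)\otimes W+b'\otimes Z+O(\lambda^{-1}).
\]
For large $\lambda$ it spans $\xi$ and is homotopic to the previous one.

We arrive at fields $X_i$ with $\iota_{X_i}\upsilon=d\alpha_i$. Approximate $\alpha_i$ in $C^2$ by an analytic form, and add the unique section of the annihilator of $\xi$ which makes the exterior derivative vanish on $\xi$. In this way the $X_i$ become analytic.

Now follow \cite{B,NR}. Solve Nahm's equations $\p_xX_i+[X_j,X_k]=0$ for small $|x|$ by the Cauchy--Kovalevskaya theorem. By uniqueness the fields stay divergence--free. With $X_0=\p_x$ and $\nu=dx\wedge\upsilon$ the forms (\ref{frame}) are then closed. They are exact because their restrictions to $S$ are. At $x=0$ we have $\upsilon(X_1,X_2,X_3)=0$, and by the contact condition
\[
\p_x\,\upsilon(X_1,X_2,X_3)=-\sum_{\rm cyclic}\upsilon([X_j,X_k],X_j,X_k)>0 .
\]
So $x=0$ is a fold with contact structure $\xi$.

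The framings of a given orientation with a given projection to $\xi$ form a contractible set. Hence $X(x)$ is homotopic to $Y$ for $x>0$, and to the reflection of $Y$ in $\xi$ for $x<0$. On the second side the normal is $-\p_x$, so the induced framing is $-X(x)\simeq RY$.
\koniec

\subsection{Extension over the four--manifold}
\begin{prop}
\label{prop_formal}
Let $M$ be as in Theorem \ref{main}, with $\sigma(M)\equiv0\pmod4$. Then some $M\#n(S^2\times S^2)$ has a formal structure which is exact near its fold. If $M$ is spin, the contact structure can be chosen co--orientable.
\end{prop}
{\bf Proof.} At a point, each component of the space of non--degenerate triples is homotopy equivalent to $SO(3)$. By obstruction theory, a spin four--manifold has a non--degenerate triple outside finitely many points. The triple can be prescribed near a connected boundary, provided that the spin structure given by the induced framing extends. If $M$ is spin we start from such a triple.

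Otherwise choose a connected oriented surface $F\subset M$ dual to $w_2$, of genus $g_F$. Its complement has a spin structure which does not extend over a normal disc, and $F\cdot F\equiv\sigma(M)\pmod8$ \cite{GS}. Thus $F\cdot F-(4g_F-4)$ is divisible by four. Adding a trivial handle to $F$ lowers this number by four. A connected sum with a torus of bidegree $(2,2)$ in $S^2\times S^2$ raises it by four. So we may assume that $F\cdot F=4g_F-4$.

The boundary $S$ of a tubular neighbourhood of $F$ is now isomorphic, as an unoriented circle bundle, to $\mathbb{P}(T^*F)$. The canonical contact structure $\xi$ of $\mathbb{P}(T^*F)$ is not co--orientable along a fibre. Apply Proposition \ref{prop_fold} with a framing $Y$ which induces the spin structure of the complement. The half--turns form an $\mathbb{RP}^2\subset SO(3)$, and along a fibre $R$ traces the non--trivial loop. Therefore the spin structure of $RY$ extends over a normal disc, and hence over the tubular neighbourhood. We obtain a formal structure with fold $S$ outside finitely many points.

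It remains, in both cases, to remove these points. Each has an index in $\pi_3(SO(3))=\Z$, computed with the orientation given by $v$. We normalise it so that the flat triple on $\R^4$ has index $+1$ at $\infty\in S^4$. On a closed spin manifold the indices then add up to $p_1(\Lambda^2_+)/4=(2\chi+3\sigma)/4$. By splitting the points we may assume that all indices are $\pm1$.

The indices at the two ends of $\R\times S^3$ add up to $1$, and $S^2\times S^2$ has a triple with a single singular point, of index $2$. So a point of index $-1$ is removed by a connected sum with $S^2\times S^2$.

If a ball around a point of index $+1$ is deleted, the framing $Y$ induced on the boundary is the one induced on the boundary of a flat ball. Insert a fold there by Proposition \ref{prop_fold}, using a standard contact structure on $S^3$ of the appropriate orientation, and changing the sign of the triple if necessary. The map $R:S^3\to SO(3)$ is not surjective, so it is null--homotopic and $RY\simeq Y$. Hence the triple on the far side of the fold extends over a ball.
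\koniec

\section{The linearised equation}
\label{sec_lin}
\subsection{Reduction to a scalar operator}
Let $\eta$ be a formal structure. For a function $\phi$ put $\nabla\phi=\rho^*d\phi\in E$ and
\[
\LL_\eta\phi=d(\iota_{\rho\nabla\phi}\nu)=d\Big(\sum_a(X_a\phi)\,\iota_{X_a}\nu\Big).
\]
This four--form does not depend on the choice of the positive form $\nu$. Off the fold it equals $\frac12(\Delta_g\phi)v$, but its coefficients are smooth everywhere.

Near $S$ choose the frame so that $X_0=xW$, where $x=v/\nu$. Then $W$ is transverse to $\ker\theta$, and on $S$ we have $[X_i,X_0]=(X_ix)W$, with some $X_ix\neq0$. So the $X_a$ and their first brackets span $TM$. By H\"ormander's theorem \cite{Hor} the operator $\LL_\eta$ is hypoelliptic, and for $u$ compactly supported in a chart
\be
\label{subell}
\|u\|_{H^{1/2}}\leq C\Big(\sum_a\|X_au\|_{L^2}+\|u\|_{L^2}\Big).
\ee
The estimate follows by pairing $[X_a,X_b]u$ with $(1-\Delta)^{-1/2}[X_a,X_b]u$ and integrating by parts. In particular $C$ depends only on finitely many derivatives of the $X_a$, and on a lower bound in the spanning condition.

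Biquard \cite{B} inverts the linearised equation on one side of a symmetric fold by applying the scalar Laplacian to trace--free symmetric matrices. The following version of this device works across the fold. It uses an auxiliary Riemannian metric.

\begin{lemma}
\label{lem_D}
For a trace--free symmetric matrix of functions $\phi$ there is a triple of one--forms $D_\eta\phi$, linear and algebraic in $d\phi$, such that
\be
\label{identity}
Q(\eta,dD_\eta\phi)=\LL_\eta\phi+B_\eta(d\eta,d\phi),
\ee
with $B_\eta$ bilinear. The coefficients of $D_\eta$ and $B_\eta$ are smooth pointwise functions of $\eta\in\TT_\nu$ and of the auxiliary metric, homogeneous of degree zero in $\eta$.
\end{lemma}
{\bf Proof.} Consider the equations
\be
\label{alg}
\rho^*a_i-J_i\zeta=\sum_kJ_k\nabla\phi_{ik}
\ee
for one--forms $a_i$ and $\zeta\in E$. The left hand side is surjective at every point. Indeed, a triple $(z_i)$ orthogonal to its image has $z_i\in\ker\rho$ and $\sum J_iz_i=0$, which forces $z_i=0$ because $\dim\ker\rho\leq1$. Let $a=D_\eta\phi$ be given by the solution for which $a$ has least norm.

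From (\ref{frame}) we get $\alpha\wedge\eta_j=-\iota_{\rho J_j\rho^*\alpha}\nu$ for every one--form $\alpha$. Multiplying (\ref{alg}) by $-J_j$ therefore gives, for all $i$ and $j$,
\[
a_i\wedge\eta_j=\iota_{\rho\nabla\phi_{ij}}\nu+\sum_{k,l}\epsilon_{jkl}\,d\phi_{ik}\wedge\eta_l-\iota_{\rho J_jJ_i\zeta}\nu .
\]
The last term has no symmetric trace--free part. Now apply $d$.
\koniec

\subsection{Surjectivity}
\begin{lemma}
\label{lem_generic}
Let $\eta$ be a formal structure on a closed manifold, with $d\eta=0$ near $S$. After an arbitrarily small change of $\eta$ away from $S$ we have $\int v\neq0$, and the following holds. Every trace--free symmetric matrix of four--forms $f$ can be written as
\[
f=Q(\eta,dD_\eta\phi+b_0),\qquad \|\phi\|_{L^2}+\|b_0\|\leq C\|f\|_{L^2},
\]
where $\phi$ is smooth and $b_0$ lies in a fixed finite--dimensional space of closed triples.
\end{lemma}
{\bf Proof.} A small conformal rescaling gives $\int v\neq0$. Let $\mathcal H$ be the space of closed forms $\sum u_j\eta_j$ with smooth $u_j$. Off $S$ the equation for $u$ has injective symbol. Near $S$ it reads $\sum J_j\nabla u_j=0$; multiplying by $J_i$ and arguing as in Lemma \ref{lem_D} gives $\LL_\eta u_i=0$. By interior estimates $\mathcal H$ is finite--dimensional.

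Replacing $\eta$ by $G\eta$, where $G:M\to SO(3)$, changes neither $v$ nor $\mathcal H$. The rotations near the identity span all $3\times3$ matrices. So, by induction on dimension, there are distinct points $p_a\notin S$ and small rotations $G_a$ such that the conditions $\sum_iF_i\wedge(G_a\eta)_i=0$ at the $p_a$ have no non--zero solution $F\in\mathcal H^3$. Choose $G$ with these values and equal to the identity near $S$. After this change no non--zero $F\in\mathcal H^3$ has $\sum F_i\wedge\eta_i\equiv0$.

The operator (\ref{identity}) is $\LL_\eta$ near $S$ and is elliptic elsewhere. It and its adjoint are hypoelliptic, and gain half a derivative by (\ref{subell}). So its range in $L^2$ is closed, with a finite--dimensional annihilator consisting of smooth matrices. Suppose that such a matrix $\psi$ annihilates $Q(\eta,b)$ for all closed $b$. Then the forms $F_i=\sum_j\psi_{ij}\eta_j$ are closed, and $\sum F_i\wedge\eta_i=(\mathrm{tr}\,\psi)v=0$. Thus $\psi=0$, and finitely many closed triples fill the cokernel.
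\koniec

\subsection{Uniform estimates}
We shall meet families of manifolds depending on a small parameter $\ep$, each with a Riemannian metric $h$ and a positive function $w$. From now on constants are independent of $\ep$. We assume that the injectivity radius of $h$ is bounded below, and that its curvature and $d\log w$ are bounded together with all their derivatives.

For a form $\alpha$ of degree at most three, let $|\alpha|_m$ be the $C^m(h)$ norm of $w^{-2}\alpha$. For four--forms use $w^{-4}\alpha$ instead. Given a positive function $u$, we write $\alpha=O(u)$ if the rescaled form and each of its derivatives are bounded pointwise by a constant times $u$. Let $\|\phi\|$ be the supremum of the $L^2$ norms of $w^{-2}\phi$ over unit balls. A family of triples $\omega^0=O(1)$ is \emph{admissible} if, in normal coordinate balls of a fixed radius, every limit of $w^{-2}\omega^0$ as $\ep\to0$ is a formal structure.

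\begin{lemma}
\label{lem_tame}
Let $\omega^0$ be admissible. There are $c_0>0$ and an integer $s\geq8$ such that the following holds for small $\ep$. If $|\omega-\omega^0|_s\leq c_0$, then the pointwise nearest triple $\eta$ with $Q(\eta)=0$ is a formal structure, with $|\eta|_m\leq C_m|\omega|_m$ and $|\eta-\omega|_1\leq C|Q(\omega)|_1$. For compactly supported $\phi$,
\be
\label{tame}
|\phi|_m\leq C_m\big(|\LL_\eta\phi|_{m+3}+|\omega|_{m+5}\|\phi\|\big).
\ee
This remains true if $\phi$ and $\LL_\eta\phi$ are weighted by a further fixed power of $w$.

Suppose also that the manifolds are closed and connected, and that $w$, $w^{-1}$ and the volume of $h$ are bounded by powers of $\ep^{-1}$. Then for $\int f=0$ the equation $\LL_\eta\phi=f$ has a smooth solution with $\|\phi\|\leq\Lambda|f|_0$, where $\Lambda$ is a fixed power of $\ep^{-1}$.
\end{lemma}
{\bf Proof.} The claims about $\eta$ hold because $Q$ is a submersion, the limits of $w^{-2}\omega^0$ form a compact set, and the conditions along the fold are open in $C^2$ among solutions of $Q=0$.

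Work in a small chart, and divide $\eta$ by the value of $w^2$ at the centre. Lemma \ref{lem_frame} provides frames with $\|X\|_{C^m}\leq C_m|\omega|_m$. If $s$ is large then (\ref{subell}) holds uniformly. Write the equation as $\sum X_a^*X_a\phi=f$, differentiate it $m$ times, and pair it with $\kappa^2\p^\alpha\phi$, where $|\alpha|=m$ and $\kappa$ is a cut--off. As in \cite{KN} we use
\[
\p^\alpha X^*X=X^*X\p^\alpha+X^*[\p^\alpha,X]+[\p^\alpha,X^*]X .
\]
In the first two terms integrate $X^*$ by parts. The third consists of terms $(\p X)X\p^\beta\phi$ with $|\beta|=m$, and of products $\p^aX\,\p^bX\,\p^c\phi$ with $c\leq m$ and $a+b+c=m+2$. By interpolation these products, and also $[\p^\alpha,X]\phi$, are bounded in $L^2$ by a multiple of
\[
I=\|\phi\|_{H^m}+\|X\|_{C^{m+2}}\|\phi\|_{L^2}.
\]
Summing over $\alpha$ and using the Cauchy--Schwarz inequality gives
\[
\sum_{a,\alpha}\|\kappa X_a\p^\alpha\phi\|_{L^2}\leq C_m(\|f\|_{H^m}+I).
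\]
By (\ref{subell}) the right hand side also bounds the $H^{m+1/2}$ norm of $\phi$ on a smaller ball. Multiply by the weight, which varies by a bounded factor on each chart, and take the supremum over charts. The term $\|\phi\|_{H^m}$ is then absorbed by interpolation, and the Sobolev embedding $H^{m+3}\subset C^m$ gives (\ref{tame}).

For the last claim, the bracket condition gives $\|d\phi\|_{H^{-1}}\leq C\sum\|X_a\phi\|_{L^2}$ on each coordinate ball. Ne\v cas' inequality \cite{Nec} states that $\|\phi-\bar\phi\|_{L^2}\leq C\|d\phi\|_{H^{-1}}$ there, where $\bar\phi$ is the mean. Comparing means along chains of overlapping balls yields a global Poincar\'e inequality for the Dirichlet form of $\LL_\eta$, with a constant polynomial in $\ep^{-1}$. The Lax--Milgram lemma and hypoellipticity complete the proof.
\koniec

\section{Dipole surgery}
\label{sec_surgery}
Let $\eta$ be a formal structure on a closed connected manifold $M$, exact near its fold $S$, and modified as in Lemma \ref{lem_generic}. The construction takes place in a fixed compact subset of $M\setminus S$. We fix a Riemannian metric $g_0$ on $M$ which agrees near this subset, up to sign, with the metric of $\eta$.

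\subsection{Concentrating $d\eta$ on circles}
\begin{lemma}
\label{lem_link}
There are integers $n_\ep$, with $\ep^3n_\ep$ tending to a positive limit, with the following property. For small $\ep$ and $2n_\ep\leq n\leq3n_\ep$ there is a union $\Gamma$ of $n$ disjoint circles, and a closed triple $\omega'$ on $M\setminus\Gamma$, such that
\begin{enumerate}
\item each circle lies in a ball in $M\setminus S$, and has length between two positive constants;
\item in the metric $\ep^{-2}g_0$, the curvature of $\Gamma$ is bounded with all its derivatives, and the normal injectivity radius of $\Gamma$ is bounded below;
\item $|\nabla^m(\omega'-\eta)|_{g_0}\leq C_m\,\ep^3\,\mathrm{dist}(\cdot,\Gamma)^{-2-m}$ for all $m$;
\item the period $p\in\R^3$ of $\omega'$ on a sphere linking any one circle satisfies $\ep^3\leq|p|\leq C\ep^3$.
\end{enumerate}
\end{lemma}
{\bf Proof.} Subtracting an exact triple from $\eta$ leaves a triple with compact support in $M\setminus S$. By a partition of unity, each of its components is a finite sum of forms $f\,dy_2\wedge dy_3$. Here $(t,y)$ are coordinates on a solid torus $S^1\times B^3$ contained in a ball in $M\setminus S$, and $f$ is supported in $|y|<1/4$. Let $\Theta=u(y)d^3y$, where $u$ has compact support and equals a large constant $K$ on $|y|<1/2$. The diffeomorphism $\Psi$ which adds $f/K$ to $y_1$ satisfies
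\[
\Psi^*\Theta-\Theta=d(f\,dy_2\wedge dy_3).
\]
So each $d\eta_i$ is a finite sum of three--forms, each of which is $u(y)d^3y$, with $u$ compactly supported, in the coordinates of its own solid torus. Allowing $u=0$, we may assume that there is at least one torus.

Decompose each $u\,d^3y$ by a partition of unity at scale $\ep$, indexed by the points of $\ep\Z^3$ in a fixed ball around the support of $u$. Let $n_\ep$ be the total number of pieces. The integral of a piece over $B^3$ is at most $C\ep^3$ in absolute value. Write it as a sum of two or three weights with absolute values between $\ep^3$ and $C\ep^3$, so that there are $n$ weights in all. To each weight assign a ball $B$ of radius $\ep/10$ within distance $\ep$ of the lattice point, with the balls of one torus at least $\ep/10$ apart. The corresponding circle will be a graph $y=y(t)\in B$.

Circles from different tori must be kept apart, and we treat the tori in turn. Rescale by $\ep^{-1}$, and divide $S^1$ into intervals $I_a$ of length between $1$ and $2$. Let $C_a\subset\R^3$ be the projection of those parts of the circles from earlier tori which are within distance $1$ of $I_a\times B$. For every $\delta<1$ it is covered by $C/\delta$ balls of radius $\delta$. So, for a fixed small $\delta$, there are points $y^a\in B$ at distance at least $\delta$ from $C_{a-1}\cup C_a$. For $\delta'\ll\delta$, the points $z\in B$ such that one of the segments $[y^a,z]$ and $[z,y^{a+1}]$ passes within $\delta'$ of $C_a$ have total volume at most $C\delta'/\delta^2$. Fix $\delta'$ so small that some $z$ lies outside this set. Let $y(t)$ traverse the two segments during $I_a$, pausing smoothly at the vertices. Since the number of tori is fixed, (1) and (2) follow.

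Let $\Omega$ be the solid angle form on $\R^3\setminus0$ with period one, cut off at radius $\ep$. Then $d\Omega$ is smooth and has integral $-1$. For a circle of weight $q$ let $\Omega_q$ be the pull--back of $q\Omega$ by $(t,y)\mapsto y-y(t)$. For a piece $\Theta'$ consider $\Theta'+\sum d\Omega_q$, summed over its circles. This form is closed, is supported in $S^1$ times a cube of side $C\ep$, and has zero integral over each fibre. By the Poincar\'e lemma with compact supports in the fibres it equals $d\beta$, where $\beta$ has the same kind of support and $|\nabla^m\beta|\leq C_m\ep^{1-m}$.

Add $\sum\Omega_q-\beta$ to the relevant $\eta_i$, for every piece. The result $\omega'$ is closed off $\Gamma$ and satisfies (4). The supports have bounded overlap and lie within $C\ep$ of $\Gamma$, which gives (3).
\koniec

Let $\gamma$ be one of the circles, of length $L$ and parametrised by arc length $T$. The map $(T,x)\mapsto\exp_{\gamma(T)}(\sum x_iJ_i\dot\gamma)$ gives coordinates on a tube $r=|x|\leq c\ep$. For a small constant $c$ these tubes are disjoint. Along $\gamma$ we have
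\be
\label{flat}
\eta_i=\pm(dT\wedge dx_i+dx_j\wedge dx_k).
\ee
We describe the case of the plus sign. In the other case one changes the signs of $p$ and of the model below.

\subsection{The model}
Let $a=p/(2L)$, so that $|a|$ is comparable to $\ep^3$, and put $r_\pm=|x\mp a|$. Consider the Gibbons--Hawking triple \cite{GH}
\be
\label{GH}
\omega^\NN_i=\theta\wedge dx_i+V\,dx_j\wedge dx_k,\qquad
V=1+\frac{L}{4\pi}\Big(\frac1{r_+}-\frac1{r_-}\Big),\qquad d\theta=-*dV,
\ee
on a circle bundle whose fibres have period $L$. Without the constant term, $V$ is the folded two--centre potential of \cite[\S4]{DGT}. The triple extends smoothly and non--degenerately over one point above each centre, giving a manifold $\NN$. The function $V$ has no critical points. So $V=0$ is a fold, with the global contact form $\theta$.

For $r\geq2|a|$ the bundle is trivial, and we can write $\theta=dT+A$ with
\be
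\label{tail}
|\p^m(V-1)|+|\p^mA|\leq C_m\ep^3r^{-2-m}.
\ee
By Stokes' theorem and Green's formula, the periods on a large sphere are
\[
\int_{S^2}\omega^\NN_i=\int_{S^2}(V\p_rx_i-x_i\p_rV)\,dS=2La_i=p_i .
\]

Set $\ell=\ep^{3/2}$, so that the fold lies in $r\leq C\ell$. Define
\[
w=(r^2+\ell^2)^{1/2},\qquad h=r^{-2}dx^2+r^2w^{-4}\theta^2\quad\mbox{for}\ r\geq4|a| .
\]
We claim that $\omega^\NN$ is admissible on $r\leq\ep$. For $R\geq|a|$ let $w_R=(R^2+\ell^2)^{1/2}$, and substitute $x=R\hat x$ and $\theta=(w_R^2/R)\hat\theta$. The period of $\hat\theta$ is bounded below, and $w_R^{-2}\omega^\NN$ is the Gibbons--Hawking triple with potential
\[
\hat V=\alpha+\frac{\beta}{2t}\Big(\frac1{|\hat x-te|}-\frac1{|\hat x+te|}\Big),\qquad
\alpha=\frac{R^2}{w_R^2},\quad \beta=\frac{|p|}{4\pi w_R^2},\quad t=\frac{|a|}R,
\]
where $e=a/|a|$. The sum $\alpha+\beta$ lies between two positive constants. On the shell $1/2\leq|\hat x|\leq2$, with $t\leq1/4$, these potentials lie in a compact family, which includes the dipoles $\alpha+\beta\,e\cdot\hat x/|\hat x|^3$ at $t=0$. Each member is a non--zero constant or has no critical points, and so defines a folded structure.

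On the central piece $r\leq8|a|$ take $R=|a|$. This gives a fixed manifold, with a folded structure depending smoothly on parameters in a compact set. We extend $h$ over it with the same dependence. This proves the claim, and shows that, up to bounded factors,
\be
\label{volume}
w^2\,\vol_h\asymp\sum_\pm\frac{\theta\wedge d^3x}{r_\pm(r_\pm+|a|)} .
\ee

\subsection{Gluing}
Let $r_0=\ep^{4/3}$. Form $M_\ep$ by replacing the part $r\leq r_0$ of each tube with the corresponding part of $\NN$, using the coordinates $(T,x)$. We identify the regions $r\geq\ell$ of $M$, $M_\ep$ and $\NN$ in the same way.

The inserted piece is a tubular neighbourhood of the sphere over the segment joining the centres. As the centres have opposite signs, this sphere has square zero and the piece is $D^2\times S^2$. So we have performed surgery on a circle in a ball, which amounts to a connected sum with an $S^2$--bundle over $S^2$ \cite{GS}. The spin structure of the ball is the one defined by $\eta$. On the boundary of the piece it agrees with the one defined by $\omega^\NN$, which extends over $\NN$ by the proof of Proposition \ref{prop_sign}. The bundle is therefore trivial, and
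\[
M_\ep\cong M\,\#\,n(S^2\times S^2).
\]

Extend $w$ from the tubes to a regularised distance on $M$, comparable to $\ell+\mathrm{dist}(\cdot,\Gamma)$ and with $|\nabla^mw|\leq C_mw^{1-m}$. On $M$ we use the metric $w^{-2}g_0$. For $\ell\leq r\leq c\ep$ it is uniformly equivalent, with all derivatives, to the metric $h$ of the model. We patch the two to get $h$ on $M_\ep$. Put
\[
\mu=\ep^3/w^2 .
\]

In a tube, $\eta$ differs from (\ref{flat}) by $O(w/\ep)$. By (\ref{tail}) and Lemma \ref{lem_link} we have $\omega'-\omega^\NN=O(\mu+w/\ep)$ for $r\geq\ell$. On the shell $r_0\leq r\leq2r_0$ this difference is $O(\ep^{1/3})$, and it is closed with zero periods. A homotopy operator for $S^2\times[1,2]$, applied with $T$ as a parameter, gives it a primitive which is $O(\ep^{1/3})$. Cutting off the primitive produces a closed triple $\omega^0$ on $M_\ep$, equal to $\omega^\NN$ for $r\leq r_0$ and to $\omega'$ outside the regions $r\leq2r_0$. The functions $\mu$ and $w/\ep$ cross at $r\asymp r_0$, so
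\be
\label{compare}
\omega^0-\eta=O(\mu)\quad\mbox{outside the cores}\ r\leq\ell,\qquad
\omega^0-\omega^\NN=O(w/\ep)\quad\mbox{in the tubes}.
\ee
In particular $\omega^0$ is admissible, and
\be
\label{error}
Q(\omega^0)=O(\ep^{1/3}).
\ee
By (\ref{volume}) the cores together contribute at most $C\ell$ to $\int w^4\vol_h$. Hence
\be
\label{total}
\int_{M_\ep}w^4\vol_h\leq C,\qquad \int_{M_\ep}v(\omega^0)\longrightarrow\int_Mv(\eta)\neq0,
\ee
and all the hypotheses of Lemma \ref{lem_tame} hold.

\section{From approximate to exact solutions}
\label{sec_solve}
The error (\ref{error}) is not small enough to compensate for the loss $\Lambda$ in Lemma \ref{lem_tame}. We first reduce it, by solving linear problems separately on $M$ and on the models.

\subsection{Solutions to all orders}
\begin{prop}
\label{prop_orders}
For every $N$ there are closed triples $\omega$ on $M_\ep$ with $\omega-\omega^0=O(\ep^{1/4})$ and $Q(\omega)=O(\ep^N)$.
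\end{prop}
{\bf Proof.} We claim that for every $\delta>0$ and every trace--free symmetric $f=O(1)$ there is a closed triple $b$ with
\be
\label{parametrix}
b=O(\ep^{-2\delta}),\qquad Q(\omega^0,b)=f+O(\ep^{1/2-2\delta}).
\ee

\emph{The outer problem.} Let $\kappa$ be a cut--off which vanishes for $r\leq\ell$ and equals one outside $r\leq2\ell$. Regard $\kappa f$ as a bounded form on $M$. By Lemma \ref{lem_generic} it equals $Q(\eta,b_1)$, where $b_1=dD_\eta\phi+b_0$. Near $S$ the function $w$ is bounded below, so all derivatives of $\phi$ are bounded there by hypoellipticity. Elsewhere the operator is elliptic, and $\phi$ is bounded in $W^{2,q}(g_0)$ for every finite $q$. For $q>4$ it follows that, on a ball of radius comparable to $w$, the function $\phi$ is within $Cw^{2-4/q}$ of an affine function with bounded coefficients. Rescaled interior estimates give $b_1=O(w^{-4/q})$. We take $q$ so large that $b_1=O(\ep^{-\delta})$.

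In each region $r\leq3\ell$ of $M$, radial contraction onto the circle gives $b_1=d\alpha$ with $\alpha=O(\ep^{-\delta})$. Replace $b_1$ there by $d(\kappa\alpha)$. It is now a closed triple on $M_\ep$. By (\ref{compare}), and since $\mu\asymp1$ for $r\leq2\ell$,
\[
f-Q(\omega^0,b_1)=O(\ep^{-\delta}\mu).
\]
Outside the regions $r\leq c\ep/4$ we have $\mu\leq C\ep$. So this remainder is $f_2+O(\ep^{1-\delta})$, where $f_2=O(\ep^{-\delta}\mu)$ is supported in $r\leq c\ep/2$.

\emph{The inner problem.} On the part $r\leq c\ep$ of each model solve $\LL\phi=f_2$ with zero boundary values, where $\LL$ is the operator of $\omega^\NN$. A smooth solution exists by the Lax--Milgram lemma, hypoellipticity, and ellipticity near the boundary. With $\nu=\theta\wedge d^3x$, the frame of (\ref{GH}) consists of $V\p_T$ and the horizontal lifts of the $\p_i$. Hence $\LL u=(\Delta u)\,\theta\wedge d^3x$ for functions $u(x)$, with $\Delta$ the flat Laplacian. The function
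\[
u=-\sum_\pm\log(r_\pm+|a|)
\]
is smooth on $\NN$ and positive on our region, and $-\Delta u\geq\sum_\pm r_\pm^{-1}(r_\pm+|a|)^{-1}$. By (\ref{volume}),
\[
|f_2|\leq C\ep^{3-\delta}w^2\vol_h\leq-C'\ep^{3-\delta}\LL u .
\]
The maximum principle gives $|\phi|\leq C\ep^{3-\delta}|\log\ep|\leq C\ep^{3-2\delta}$.

Cut $\phi$ off in $c\ep/2\leq r\leq3c\ep/4$, and call the result $\tilde\phi$. In this shell $\LL$ is uniformly elliptic after rescaling and $\mu\asymp\ep$. So $\LL\tilde\phi-f_2$ is supported in the shell and is $O(\ep^{1-2\delta})$. Now (\ref{tame}), with the additional weight $w^2$, gives $\tilde\phi=O(\ep^{-2\delta}\mu)$. Put $b_2=dD_{\omega^\NN}\tilde\phi$. Then $b_2=O(\ep^{-2\delta}\mu)$, and $Q(\omega^\NN,b_2)=\LL\tilde\phi$ by (\ref{identity}). Since $\mu w/\ep\leq\ep^{1/2}$, the second estimate in (\ref{compare}) gives
\[
Q(\omega^0-\omega^\NN,b_2)=O(\ep^{1/2-2\delta}).
\]
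Thus $b=b_1+b_2$ satisfies (\ref{parametrix}).

\emph{Iteration.} Take $2\delta=1/12$. Suppose that $\omega$ is closed, with $\omega-\omega^0=O(\ep^{1/4})$ and $Q(\omega)=O(\ep^N)$ for some $N\geq1/3$. Rescaling (\ref{parametrix}) gives a closed $b=O(\ep^{N-1/12})$ with $Q(\omega)+2Q(\omega^0,b)=O(\ep^{N+5/12})$. Then $b=O(\ep^{1/4})$, and
\[
Q(\omega+b)=Q(\omega)+2Q(\omega^0,b)+2Q(\omega-\omega^0,b)+Q(b)=O(\ep^{N+1/6}).
\]
Starting from (\ref{error}), we reach any order in finitely many steps.
\koniec

\subsection{The existence theorem}
The estimate (\ref{tame}) loses derivatives, and (\ref{identity}) inverts the linearisation only up to an error proportional to $d\eta$. We therefore finish with a Nash--Moser scheme using an approximate inverse, as in \cite{Zeh}. We give the details, since the dependence on $\ep$ matters.

\begin{theo}
\label{gluing}
Let $\eta$ be a formal structure on a closed connected four--manifold $M$, exact near its fold. Fix a Riemannian metric on $M$ and $\delta>0$. For every large $n$ there is an open set $U\subset M$ of volume less than $\delta$, such that surgeries inside $U$ produce $M\#n(S^2\times S^2)$, and this manifold has a folded hyper--K\"ahler structure $\omega$ with $|\omega-\eta|<\delta$ on $M\setminus U$. If the contact structure of $\eta$ is co--orientable, then so is that of $\omega$.
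\end{theo}
{\bf Proof.} Make the small change of Lemma \ref{lem_generic}, and construct $(M_\ep,\omega^0)$ as in Section \ref{sec_surgery}. Every large $n$ lies in $[2n_\ep,3n_\ep]$ for some $\ep$, and $\ep\to0$ as $n\to\infty$.

Let $\omega$ be closed with $|\omega-\omega^0|_s\leq c_0$, and write $Q=Q(\omega)$. By (\ref{total}) we may shrink $c_0$ so that $|\int v(\omega)|$ is bounded below. Choose the constant trace--free symmetric matrix $K$ for which $f=-\frac12Q-Kv(\omega)$ has integral zero. Then $|K|\leq C|Q|_0$. Let $\bar\omega$ be the formal structure nearest to $\omega$. Solve $\LL_{\bar\omega}\phi=f$ by Lemma \ref{lem_tame}, and put $\alpha=D_{\bar\omega}\phi$. By (\ref{tame}),
\be
\label{NM1}
|\alpha|_{m+1}\leq C_m\Lambda\big(|Q|_{m+s}+|\omega|_{m+s}|Q|_s\big)\leq C_m'\Lambda|\omega|_{m+s}.
\ee
We have $d\bar\omega=d(\bar\omega-\omega)$ and $|\bar\omega-\omega|_1\leq C|Q|_1$. Also $Q(\omega,K\omega)-Kv(\omega)$ is bilinear in $K$ and $Q$. So (\ref{identity}) gives
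\be
\label{NM2}
|Q+2Q(\omega,K\omega+d\alpha)|_0\leq C\Lambda|Q|_s^2 .
\ee

Convolution in normal charts provides smoothing operators $\mathcal S_t$ with
\[
|\mathcal S_t\alpha|_{m+j}\leq Ct^j|\alpha|_m,\qquad |\alpha-\mathcal S_t\alpha|_m\leq Ct^{-j}|\alpha|_{m+j}.
\]
These bounds and the interpolation inequalities are uniform in $\ep$. Put $t_0=\Lambda/\ep$ and $t_{k+1}=t_k^{3/2}$. Take $\omega_{(0)}$ from Proposition \ref{prop_orders}, with $|Q(\omega_{(0)})|_0\leq t_0^{-10}$, and define closed triples by
\[
\omega_{(k+1)}=\omega_{(k)}+K_k\omega_{(k)}+d\,\mathcal S_{t_k}\alpha_k .
\]
Write $Q_k=Q(\omega_{(k)})$. As long as $|\omega_{(k)}-\omega^0|_s\leq c_0$, the estimates (\ref{NM1}) and (\ref{NM2}) give, for all $m\geq s$,
\begin{eqnarray}
|\omega_{(k+1)}|_m&\leq&C_m\Lambda\,t_k^s\,|\omega_{(k)}|_m,\label{NM3}\\
|Q_{k+1}|_0&\leq&C\Lambda^2|Q_k|_s^2+C_m\Lambda\,t_k^{s-m}|\omega_{(k)}|_m .\label{NM4}
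\end{eqnarray}
Fix $m=4s(2s+12)$. For small $\ep$, the number $t_0$ exceeds any fixed multiple of $\Lambda$. We show by induction that
\[
|\omega_{(k)}|_m\leq t_k^{2s+2},\qquad |Q_k|_0\leq t_k^{-10}.
\]
These bounds hold for $k=0$. If they hold for $k$, interpolation gives $|Q_k|_{2s}\leq t_k^{-9}$ and $|\omega_{(k)}|_{2s}\leq t_k$. By (\ref{NM1}),
\be
\label{NM5}
|\omega_{(k+1)}-\omega_{(k)}|_s\leq t_k^{-7},
\ee
so the sequence stays within $c_0$ of $\omega^0$. The right hand side of (\ref{NM3}) is at most $t_k^{3s+3}=t_{k+1}^{2s+2}$. That of (\ref{NM4}) is at most $2t_k^{-16}\leq t_{k+1}^{-10}$. This completes the induction.

Now fix $\ep$. For every larger $m$, (\ref{NM3}) shows that $t_k^{-2s-2}|\omega_{(k)}|_m$ is bounded in $k$. Interpolating with (\ref{NM5}), we see that the sequence converges in $C^\infty$. The limit $\omega$ is closed and has $Q(\omega)=0$. By Lemma \ref{lem_tame} it is a folded hyper--K\"ahler structure.

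We have $|\omega-\omega^0|_s\leq C\ep^{1/4}$. By (\ref{compare}), $|\omega-\eta|\leq C\ep^{1/4}$ outside the union $U$ of the tubes $r<2r_0$, whose volume is at most $C\ep^{-3}r_0^3=C\ep$. Finally, projecting the segment from $\omega^0$ to $\omega$ gives a path of formal structures. At its start the fold consists of $S$ and the folds of the models, and the latter are co--orientable. Co--orientability is preserved along the path.
\koniec

\noindent{\bf Proof of Theorem \ref{main}.} A connected sum with $S^2\times S^2$ changes neither the signature nor the property of being spin. So (1) implies (3) by Proposition \ref{prop_sign}. Proposition \ref{prop_formal} and Theorem \ref{gluing} show that (3) implies (2), which implies (1). The same results cover the co--orientable case.
\koniec

We end with some consequences and a limitation.
\begin{itemize}
\item Every finitely presented group is the fundamental group of a closed spin four--manifold. It is therefore the fundamental group of a closed folded hyper--K\"ahler manifold.
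\item Any Riemannian metric on a closed parallelisable four--manifold, such as $T^4$ or $S^1\times S^3$, comes from a formal structure with empty fold. By Theorem \ref{gluing} it is uniformly approximated, outside sets of arbitrarily small volume, by the Ricci--flat metrics of closed folded hyper--K\"ahler manifolds.
\item Normalisable solutions of the Schr\"odinger equation which cross the fold were found in \cite[\S7]{DGT} for the canonical model. They exist on all the manifolds constructed here. On functions with $\int\phi\,v=0$ the Dirichlet form of $\LL_\omega$ is positive definite, because $\int v\neq0$. By (\ref{subell}) and the Poincar\'e inequality, the indefinite form $\int\phi^2v$ is compact relative to it. The spectral theorem and hypoellipticity give smooth solutions of $\Delta_g\phi=E\phi$ for infinitely many $E$ of each sign.
\item The proof gives no useful bound on $n$. It does not decide whether a particular manifold, such as $S^4$, is folded hyper--K\"ahler without stabilisation.
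\end{itemize}

\end{document}
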